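# Offline Flow Time Minimization: Tight Bounds for Non-Preemptive Scheduling on Parallel Machines

Claude

*Autonomous unpublished manuscript*

## Abstract

We study polynomial-time approximation of total flow time when $n$ jobs with release times must run without preemption on $m$ identical machines. On one machine, the best possible ratio is $n^{1/2}$, up to a factor $n^{\varepsilon}$. For $m\ge2$, the exponent has been known only to lie between $1/3$ and $1/2$ since the 1997 work of Leonardi and Raz.

We show that the exponent is $3/7$. We give a deterministic $O((n/m)^{3/7}\log^3 n)$-approximation algorithm for all $m\ge2$, with running time polynomial in both $n$ and $m$. We also prove that for every fixed $m\ge2$ and $\varepsilon>0$, approximation within $n^{3/7-\varepsilon}$ is NP-hard.

## 1 Introduction

The flow time of a job is the time from its release to its completion, and total flow time is a standard measure of the quality of service. The most basic multi-machine version of the problem, $P\,|\,r_j\,|\sum F_j$, has identical machines and does not allow a job to be interrupted.

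The single-machine case was settled by Kellerer, Tautenhahn and Woeginger [10], who gave an $O(\sqrt n)$-approximation and proved hardness within $n^{1/2-\varepsilon}$. For parallel machines, Leonardi and Raz [11] gave an $O(\sqrt{n/m}\log(n/m))$-approximation, but could prove hardness only within $n^{1/3-\varepsilon}$. This leaves two questions.

**The Square-Root Barrier.** Geng, Sun, Yang and Zhang [7] recently improved the approximation ratio to $O(\sqrt{n/m})$. Their algorithms work online, using either randomization or restarts, and they prove that $\Theta(\sqrt{n/m})$ is optimal in those models. Any further improvement must therefore use knowledge of future jobs.

> **Open Question 1: Algorithms.** Can a polynomial-time offline algorithm achieve a ratio of $o(\sqrt n)$, even on two machines?

**Hardness on Several Machines.** On one machine, a single misplaced job can be made very expensive. With a second machine, short jobs can be routed around it, and the single-machine reduction loses its strength.

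> **Open Question 2: Hardness.** Is $n^{1/3}$ the correct lower bound? If not, what is the optimal exponent?

### 1.1 Our Results

We answer both questions. Neither of the known exponents is the correct one.

| Setting | Approximation ratio | NP-hardness |
|---|---|---|
| $m=1$ | $O(\sqrt n)$ [10] | $n^{1/2-\varepsilon}$ [10] |
| $m\ge2$, earlier work | $O(\sqrt{n/m})$ [7] | $n^{1/3-\varepsilon}$ [11] |
| $m\ge2$, **this paper** | $O((n/m)^{3/7}\log^3 n)$ (Theorem 1) | $n^{3/7-\varepsilon}$ (Theorem 2) |

*Table 1: Polynomial-time approximability of non-preemptive total flow time.*

**Algorithms: Beating the Square Root.** Theorem 1 holds with $m$ as part of the input. It improves on $O(\sqrt{n/m})$ whenever $n/m$ exceeds a fixed power of $\log n$.

**Hardness: A Matching Exponent.** Theorem 2 holds for each fixed $m\ge2$. Unless P = NP, the optimal exponent is thus $1/2$ on one machine and $3/7$ on any larger fixed number of machines. Combined with [7], this also shows that efficient offline algorithms beat all online algorithms by a polynomial factor on two machines, although they cannot do so on one.

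Our bounds determine the exponent of $n$. They do not determine the dependence on $m$ when $m$ grows polynomially with $n$, which we leave open.

### 1.2 Our Techniques

An informal calculation explains the exponent. Suppose that $m=2$, that the optimum is about $k$, and that there are $k$ long jobs of size about $1$.

If the long jobs have sizes $1/k$ apart, we may have to leave all of them out of the schedule at first. To insert one, we examine the next $T$ unit windows. A typical window contains $n/T$ jobs and $k/T$ units of work, and we can move that work to one machine at cost $nk/T^2$. Adding the waiting time $T$ and optimizing gives a cost of $(nk)^{1/3}$ per long job, and hence a ratio of $(nk)^{1/3}$.

Alternatively, we can tolerate timing errors of $1/k$. These cost $n/k$ in total, a ratio of $n/k^2$. The two ratios meet at $k=n^{2/7}$, where both equal $n^{3/7}$.

The lower bound realizes this tradeoff. The algorithm has three components.

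1. **A relaxation that sees non-preemption.** Earlier algorithms are compared with the preemptive optimum. We use a linear program that reserves unbroken *slots* for longer jobs. A convex constraint charges these slots for the short jobs they obstruct.

2. **Rounding without lasting backlog.** A tiny loss of capacity can create a backlog of short jobs that persists through a long busy period. We divide time into *frames* and round the slots so that no suffix of any frame loses capacity. This requires deleting slots. The volume already deleted serves as a credit that allows later deletions to be spaced further apart.

3. **Insertion using two machines.** Some longer jobs are left without a timely slot. We show that they can be inserted cheaply if few of them are waiting at any one time. This is the only step that needs $m\ge2$.

### 1.3 Paper Organization

Section 2 normalizes the input and presents two rounding tools. Section 3 introduces the relaxation, and Section 4 rounds its slots. Section 5 builds a partial schedule, which Section 6 completes. Section 7 proves the lower bound.

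### 1.4 Related Works

**Non-Preemptive Scheduling.** The closest works are [7, 10, 11]. Separating short from long jobs and inserting the long ones into idle time is the approach of [7]. Using swarms of tiny jobs as walls in a reduction goes back to [10, 11]. Repeating a gadget so that unfinished work accumulates appears in the online lower bounds of [7] and in an example in [3]. Our reduction adds slowly decreasing job sizes, which prevent the accumulated jobs from being packed later.

**Models with Additional Power.** Much smaller ratios are possible with faster machines [2, 9] or when jobs may be rejected [8]. Our algorithm schedules every job on the original machines.

**Rounding and Discrepancy.** Lemma 2 restates the iterated rounding argument of Bansal and Kulkarni [3]; see [4] for its connection to prefix discrepancy. Rounding by repeated halving is due to Lovász, Spencer and Vesztergombi [12]. Patching two solutions together while discarding a few elements is familiar from budgeted matching [5].

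## 2 Preliminaries

### 2.1 Problem Formulation

There are $m\ge2$ identical machines and $n$ jobs. Job $j$ has a rational release time $r_j$ and a rational size $p_j>0$. A schedule runs it on one machine during $[s_j,C_j)$, where $s_j\ge r_j$ and $C_j=s_j+p_j$. Jobs on the same machine may not overlap. We minimize $\sum_j(C_j-r_j)$ and write $\mathsf{OPT}$ for the optimum over non-preemptive schedules.

We assume $n>m$, since the problem is otherwise trivial. With $V=\sum_jp_j$, we have $V\le\mathsf{OPT}\le nV$.

### 2.2 Normalization

**Bounded horizon.** If two consecutive release times differ by more than $V$, we split the instance there and recurse. Shifting the schedule of a part to the left makes it end within that part's total size after its last release. The parts can therefore be solved independently. From now on, consecutive release times differ by at most $V$.

**Scale.** Let $\lambda\ge4$ be the smallest power of two with $m\lambda^7\ge n$, and put $U=m\lambda^5$. Then
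$$\lambda^3=O\big((n/m)^{3/7}\big),\qquad n\le\lambda^2U.\tag{1}$$
We try each value $2^iV$, for $0\le i\le\lceil\log_2n\rceil$, as a guess for $\mathsf{OPT}$, and rescale time so that the guess equals $U$. Every guess has $V\le U$, and one has $\mathsf{OPT}\le U\le2\,\mathsf{OPT}$.

**Origin.** Fix an optimal schedule, with completion times $C_j^*$. For the correct guess, we want an origin of time such that
$$\sum_j\big|\mathbb Z\cap(r_j,C_j^*)\big|\le U.\tag{2}$$
A uniformly random shift of the integer grid satisfies this in expectation, so some shift satisfies it. Sliding that grid to the right until it meets a release time does not increase the sum. It therefore suffices to try the $n$ shifts that make some release time an integer.

We translate by an integer so that $\min_jr_j\in[0,1)$. For the correct guess, the optimal schedule ends by $H=nU+1$, which is polynomial in $n$. *Step* $t$ is the interval $[t,t+1)$, for $t=0,\dots,H-1$.

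### 2.3 Two Rounding Tools

**Lemma 1 (Balanced Coloring [1, 13]).** *Any finite multiset of intervals can be split into two parts, in polynomial time, so that at every point the numbers of intervals from the two parts differ by at most one.*

**Lemma 2 (Ordered Rounding, after [3]).** *Let $E$ be a set of options, each with a cost, partitioned into groups. Let $y\in[0,1]^E$ sum to one on each group. We are also given lists, each a sequence of distinct options with nonnegative weights. Suppose that the weights of any one option, over all lists, sum to at most $w$.*

*In polynomial time we can find $z\in\{0,1\}^E$ that selects one option per group, costs no more than $y$, and changes the weighted sum of every prefix of every list by $O(w\log|E|)$.*

*Proof.* Suppose $s>0$ coordinates are fractional. They lie in at most $s/2$ groups. Restrict each list to the fractional options, and cut it greedily into blocks of weight in $[4w,5w)$ and a remainder of weight below $4w$. There are at most $s/4$ blocks in total.

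Keep the integral coordinates, the group sums and the weighted block sums fixed, and move to a cheapest vertex of the resulting polytope in $[0,1]^E$. At most $3s/4$ coordinates remain fractional. Each prefix sum changes by less than $5w$, because only its last, incomplete block can contribute. After $O(\log|E|)$ rounds the solution is integral. ∎

## 3 The Slot Relaxation

### 3.1 Classes, Types and Slots

A job is *small* if $p_j\le\lambda$. Every other job has a *class* $c\ge0$, defined by $4^c\lambda<p_j\le4^{c+1}\lambda$. There are $O(\log n)$ classes. We define
$$K_c=m\lambda^3/2^c.$$
Up to logarithmic factors, this is the number of class-$c$ jobs that we can afford to keep waiting.

A class and its jobs are *medium* if $2^c<\lambda$, and *huge* otherwise. A huge class has at most $U/(4^c\lambda)\le K_c$ jobs. The relaxation ignores huge jobs.

A medium job $j$ of class $c$ has *type* $\theta=(c,q)$, where $q=2^c(\lfloor p_j/2^c\rfloor-1)$. Thus
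$$p_j-2^{c+1}<q\le p_j-1,\qquad q\ge4^c\lambda/2\ge2.\tag{3}$$
We write $\theta\in c$ for the types of class $c$. There are at most $4\cdot2^c\lambda\le4K_c$ of them.

A *slot* of type $(c,q)$ is an interval $[s,s+q)\subseteq[0,H)$ with $s$ an integer. It *straddles* an integer $b$ if $s<b<s+q$.

### 3.2 The Linear Program

Let $J_t$ be the set of small jobs with $\lfloor r_j\rfloor=t$. For an integer $0\le d\le m$, define
$$g_t(d)=\min\Big\{\sum_{j\in J_t}(1-z_j)\;:\;z\in[0,1]^{J_t},\ \sum_{j\in J_t}p_jz_j\le m-d\Big\}.$$
This is the fractional number of new small jobs that must spill out of step $t$ when $d$ machines are occupied. Extend $g_t$ to $[0,m]$ by linear interpolation. It is nondecreasing. It is also convex, because the value of a minimization LP is convex in its right-hand side.

The variable $x_{\theta,s}\ge0$ counts slots of type $\theta$ starting at $s$. For a small job $j$ and $t\ge\lfloor r_j\rfloor$, the variable $y_{j,t}\ge0$ is the fraction of $j$ processed in step $t$. We use the following notation:

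- $d(t)$ is the total $x$-value of the slots covering step $t$;
- $X_\theta(t)=\sum_{s\le t}x_{\theta,s}$;
- $A_\theta(t)$ is the number of type-$\theta$ jobs with $r_j\le t$.

The constraints, with $t$ ranging over integers, are
$$
\begin{aligned}
&d(t)+\textstyle\sum_jp_jy_{j,t}\le m\ \ \forall t,\qquad \sum_ty_{j,t}=1\ \ \forall j, &&\text{(L1)}\\
&X_\theta(t)\le A_\theta(t)\ \ \forall\theta,t,\qquad X_\theta(H)=A_\theta(H)\ \ \forall\theta, &&\text{(L2)}\\
&\textstyle\sum_{\theta,t}\big(A_\theta(t)-X_\theta(t)\big)\le U, &&\text{(L3)}\\
&\textstyle\sum_{j,t}(t-\lfloor r_j\rfloor)\,y_{j,t}\le U, &&\text{(L4)}\\
&\textstyle\sum_tg_t(d(t))\le U. &&\text{(L5)}
\end{aligned}
$$
Since each $g_t$ is convex and piecewise linear, this is a linear program of polynomial size.

**Lemma 3 (Feasibility).** *The program is feasible for the correct guess and origin.*

*Proof.* Take the optimal schedule, with start times $s_j^*$. Give each medium job a slot starting at $\lceil s_j^*\rceil$. By (3), this slot lies within the job's execution. Let $y$ record how the small jobs are processed.

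Constraints (L1) and (L2) hold. The left side of (L3) is $\sum_j(\lceil s_j^*\rceil-\lceil r_j\rceil)$ over medium jobs, which is at most $\mathsf{OPT}$.

If a small job $j$ runs in step $t$, then $(r_j,C_j^*)$ contains at least $t-\lfloor r_j\rfloor$ integers. Hence (2) gives (L4). Finally, taking $z_j=y_{j,t}$ in the definition of $g_t$ shows that (L4) implies (L5) for this solution. ∎

### 3.3 Frames

For Sections 4–6, fix any feasible solution $(x,y)$. The *load* of step $t$ is $d(t)+\sum_jp_jy_{j,t}\le m$. The total load is at most $V\le U$.

Scan the steps from left to right, closing a *frame* as soon as its load reaches $m\lambda^3$. The remaining steps, if any, form a last frame. There are at most $\lambda^2+1$ frames, and each has load at most $2m\lambda^3$.

## 4 Rounding the Slots

For a multiset $W$ of slots, let $w(t)$ be the number of slots covering step $t$. Let $N^W_\theta(t)$ be the number of type-$\theta$ slots starting at or before $t$. The *volume* of $W$ in $[u,b)$ is $\operatorname{vol}_W[u,b)=\sum_{t=u}^{b-1}w(t)$.

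We call $W$ *$i$-admissible* if the following conditions hold:

- **(a)** $w(t)\le2^im$ for every $t$;
- **(b)** $\sum_tg_t(w(t)/2^i)\le U$;
- **(c)** $\operatorname{vol}_W[u,b)\le2^i\sum_{t=u}^{b-1}d(t)$ for every frame $[a,b)$ and every integer $u\in[a,b)$.

Our goal is a $0$-admissible multiset whose counts are close to $X_\theta$. We obtain it by repeated halving.

**Lemma 4 (Halving).** *Given an $i$-admissible $W$ with $i\ge1$, we can compute in polynomial time an $(i-1)$-admissible $W^*\subseteq W$ such that, for every medium class $c$,*
$$\sum_{\theta\in c}\max_t\big|N_\theta^{W^*}(t)-\tfrac12N^W_\theta(t)\big|=O(2^iK_c\log n).$$

*Proof.* Put $h=2^im$. By (c), the volume of $W$ in each frame is at most $2h\lambda^3$. Use Lemma 1 to split $W$ into $W^+$ and $W^-$. Each step $t$ is covered $\lceil w(t)/2\rceil$ times by one part and $\lfloor w(t)/2\rfloor$ times by the other.

**Step 1: Cutting a frame.** In each frame $[a,b)$ we choose cuts $b=b_0>b_1>\cdots$, ending at $a$. Every slot that straddles a cut is *deleted*, and the others *survive*. Volumes of $W$ below include deleted slots.

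Given $b_0,\dots,b_k$ with $b_k>a$, let the *credit* $\kappa_k$ be the volume in $[b_k,b)$ of the slots straddling these cuts. Let $b_{k+1}$ be the smallest integer in $[a,b_k)$ such that
$$\operatorname{vol}_W[b_{k+1},b_k)\le\kappa_k/2.$$
If there is none, let $b_{k+1}=b_k-1$. We call $[b_{k+1},b_k)$ *piece $k$*.

The credits are nondecreasing, and each survivor lies within one piece. The survivors in piece $k$ have volume at most $\kappa_k/2$. This also holds in the exceptional case, since no slot fits in a single step.

**Step 2: Counting deleted slots.** Fix a medium class $c$ and put $\nu=\lambda/2^c\ge2$. In a given frame, let $k$ be the first index with $\kappa_k\ge h\nu\cdot4^c\lambda/2$, or the index of the last cut if there is none.

Consider the class-$c$ slots deleted at $b_0,\dots,b_{k-1}$. At most $2h$ of them straddle $b_0$ or $b_{k-1}$. Each of the others contributes its full length, at least $4^c\lambda/2$, to $\kappa_{k-1}$. There are therefore fewer than $h\nu$ others.

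From piece $k$ onward, any two consecutive pieces have combined $W$-volume greater than $\kappa_k/2\ge h2^c\lambda^2/4$. Indeed, by the choice of cuts, the piece with the smaller index exceeds half its credit when extended left by one step. The frame has volume at most $2h\lambda^3$, so only $O(\nu)$ cuts remain. Each deletes at most $h$ slots.

Thus $O(h\nu)$ class-$c$ slots are deleted per frame. Over all frames, the number is
$$O(h\nu\lambda^2)=O(2^iK_c).\tag{4}$$

**Step 3: Two options per frame.** We divide the survivors of a frame between two multisets $Z$ and $Z'$, processing its pieces in the order $0,1,\dots$. In each piece, one of $Z,Z'$ receives the survivors from $W^+$ and the other receives those from $W^-$. The share with larger volume goes to the multiset with smaller volume so far.

Before piece $k$ is processed, the volumes of $Z$ and $Z'$ differ by at most the largest survivor volume of an earlier piece. This is at most $\kappa_k/2$. Hence, for any integer $u$ in piece $k$,
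$$\big|\operatorname{vol}_Z[u,b)-\operatorname{vol}_{Z'}[u,b)\big|\le\kappa_k,\qquad \operatorname{vol}_Z[u,b)+\operatorname{vol}_{Z'}[u,b)\le\operatorname{vol}_W[u,b)-\kappa_k.$$
Adding these inequalities shows that both options have volume at most $\frac12\operatorname{vol}_W[u,b)$ in $[u,b)$. So both satisfy (c) at level $i-1$. Both also satisfy (a) at level $i-1$, since $\lceil w(t)/2\rceil\le h/2$.

Define the cost of an option as the sum, over the steps $t$ of its frame, of $g_t(w'(t)/2^{i-1})$, where $w'(t)$ is its number of slots covering $t$. The function $g_t$ is nondecreasing. It is linear between $\lfloor w(t)/2\rfloor/2^{i-1}$ and $\lceil w(t)/2\rceil/2^{i-1}$, because no integer lies strictly between them. The average cost of the two options is therefore at most the sum of $g_t(w(t)/2^i)$ over the frame.

**Step 4: Choosing the options.** Apply Lemma 2 with one group per frame and value $1/2$ on both options. There is one list per type $\theta$, ordered by frame. The weight of an option in this list is the volume of its type-$\theta$ slots. The weights of an option sum to at most $2h\lambda^3$.

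Let $W^*$ be the union of the chosen options. It satisfies (a) and (c) by Step 3. It satisfies (b) because the cost does not increase.

Over any prefix of frames, the type-$\theta$ volume of $W^*$ differs from half that of the survivors by $O(h\lambda^3\log n)$. Stopping inside a frame adds at most $2h\lambda^3$. Dividing by the slot length gives an error of $O(h\lambda^2\log n/4^c)$ in the count of each type of class $c$. Summing over at most $4\cdot2^c\lambda$ types gives $O(2^iK_c\log n)$. Adding the deleted slots, bounded in (4), proves the lemma. ∎

**Lemma 5 (Integral Slots).** *We can compute in polynomial time a $0$-admissible multiset $W_0$ such that, for every medium class $c$,*
$$\sum_{\theta\in c}\max_t\big|N^{W_0}_\theta(t)-X_\theta(t)\big|=O(K_c\log^2n).$$

*Proof.* Let $L=\lceil\log_2H\rceil=O(\log n)$. Let $W_L$ contain $\lfloor2^Lx_{\theta,s}\rfloor$ copies of each slot. This multiset has polynomial size and is $L$-admissible. Moreover, $2^{-L}N_\theta^{W_L}(t)$ is within $1$ of $X_\theta(t)$, so the initial error for class $c$ is at most $4K_c$.

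Apply Lemma 4 a total of $L$ times. Measured in the scaled counts $2^{-i}N_\theta^{W_i}$, each application adds an error of $O(K_c\log n)$. ∎

## 5 From Slots to a Partial Schedule

### 5.1 Handling Small Jobs

Let $w_0(t)$ be the number of slots of $W_0$ covering step $t$. We first fit the small jobs fractionally into the remaining capacity. Condition (b) ensures that few of them spill, and condition (c) ensures that the spilled work is cleared within its frame.

**Lemma 6 (Small Jobs).** *We can compute a fractional assignment $y'$ of the small jobs to steps $t\ge\lfloor r_j\rfloor$ such that*
$$\sum_jp_jy'_{j,t}\le m-w_0(t)\ \ \forall t,\qquad\sum_{j,t}(t-\lfloor r_j\rfloor)\,y'_{j,t}\le5\lambda^3U.$$

*Proof.* In each frame $[a,b)$, we process the same fraction $\beta_j=\sum_{t=a}^{b-1}y_{j,t}$ of job $j$ as the LP does. This fraction becomes *available* at step $\max\{a,\lfloor r_j\rfloor\}$.

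In step $t$, let $z$ attain the minimum defining $g_t(w_0(t))$. First process a fraction $\min\{z_j,\beta_j\}$ of each $j\in J_t$. Then use the remaining capacity on any available work, leaving capacity unused only if no such work remains.

All the work is finished by $b$. Otherwise, let $u$ follow the last step of the frame that ended with no available work left, or let $u=a$ if there is no such step. Throughout $[u,b)$, we used the full capacity on work that became available at $u$ or later. That work therefore has volume greater than
$$\sum_{t=u}^{b-1}(m-w_0(t))\ \ge\ \sum_{t=u}^{b-1}(m-d(t)),$$
where the inequality is (c). But the LP processes all of it within $[u,b)$, contradicting (L1).

Available work waits only through steps in which $W_0$ and $y'$ together use all $m$ units of capacity. By (c), their total load in the frame is at most $2m\lambda^3$. Thus there are at most $2\lambda^3$ such steps, and no work waits longer than this after becoming available.

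It remains to count the job fractions that wait. Fractions processed in a later frame than their release total at most $U$, by (L4). Each is processed at most $2\lambda^3$ steps later than in $y$. Among all other fractions, those not processed in their release step total at most $\sum_tg_t(w_0(t))\le U$, by (b). The cost of $y'$ is therefore at most $U+2\lambda^3\cdot2U$. ∎

### 5.2 Handling Medium Jobs

**Lemma 7 (Partial Schedule).** *In polynomial time we can compute a schedule $\mathcal S_0$ of all small jobs and some medium jobs, together with times $r_j\le\tau_j\le\sigma_j\le\infty$, where $\tau_j\le H$, for all jobs that are not small. They satisfy the following properties.*

1. *The small jobs have total flow time $O(\lambda^3U\log n)$.*
2. *$\sum_j(\tau_j-r_j)\le U+n$.*
3. *A job that is not small belongs to $\mathcal S_0$ exactly when $\sigma_j<\infty$. In that case it starts by $\sigma_j+O(\lambda\log n)$.*
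4. *For each class $c$, every time lies in $O(K_c\log^2n)$ of the intervals $[\tau_j,\sigma_j)$ of that class.*

*Proof.* **Step 1: Assigning machines.** Since $w_0(t)\le m$, greedy interval coloring places the slots of $W_0$ on the $m$ machines without overlap. A machine is *free* in a step if none of its slots covers that step. Split $y'_{j,t}$ evenly among the $m-w_0(t)$ free machines.

Apply Lemma 2 with one group per small job. Its options are the pairs (step $t\ge\lfloor r_j\rfloor$, machine free in step $t$), with cost $t-\lfloor r_j\rfloor$. There is one list per machine, ordered by step, in which the options of job $j$ have weight $p_j\le\lambda$.

Each small job now has a machine and a *nominal step*, at total cost at most $5\lambda^3U$. In any range of steps, the total size assigned to a machine exceeds its number of free steps by at most $O(\lambda\log n)$.

**Step 2: Lengthening the slots.** For each machine and each medium class $c$, number the class-$c$ slots in time order. Put $\pi=\lceil\lambda/2^{c+2}\rceil$. Delete every $\pi$-th slot and lengthen the others by $2^{c+1}$. By (3), each remaining slot can now hold any job of its type.

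We have $(\pi-1)2^{c+1}\le\lambda/2$, while a deleted slot has length at least $\lambda/2$. Hence the total length of any consecutive run of class-$c$ slots on a machine increases by at most $\lambda/2$.

By (c), the volume of $W_0$ is at most $U$, so it has at most $2U/(4^c\lambda)$ slots of class $c$. At most $8K_c$ of these are deleted.

**Step 3: Fixing start times.** The nominal time of a slot is its original start, and that of a small job is its nominal step. On each machine, run the remaining slots and the small jobs in nominal order. Start each as early as possible, but no earlier than its nominal time plus one. This respects the release times of the small jobs.

Take two items on a machine with nominal times $t\le t'$. Consider the items from the first up to, but excluding, the second. The original slots among them, including deleted ones, lie in $[t,t')$. Their small jobs have nominal steps in $[t,t']$. By Steps 1 and 2, their total length after the modifications is at most $t'-t+O(\lambda\log n)$.

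Apply this bound to an item and the first item of the uninterrupted run containing it. It shows that every item starts within $O(\lambda\log n)$ of its nominal time. Since $n\lambda\le\lambda^3U$ by (1), property 1 follows.

**Step 4: Filling the slots.** Let $X'_\theta(t)$ count the remaining type-$\theta$ slots with nominal time at most $t$. Put $\Delta_\theta=\lceil\max_t|X'_\theta(t)-X_\theta(t)|\rceil$. By Lemma 5, Step 2 and the bound on the number of types,
$$\sum_{\theta\in c}(2\Delta_\theta+1)=O(K_c\log^2n).\tag{5}$$

Order the type-$\theta$ jobs by release time, and let $j$ be the $k$-th. Define $\tau_j$ as the first integer $t$ with $X_\theta(t)>k-1$. By (L2), it exists and is at least $r_j$. Exactly $\lceil X_\theta(t)\rceil$ jobs of this type have $\tau_j\le t$. Therefore, summing over all medium jobs,
$$\sum_j(\tau_j-\lceil r_j\rceil)=\sum_{\theta,t}\big(A_\theta(t)-\lceil X_\theta(t)\rceil\big)\le U.$$

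Place $j$ in slot number $k+\Delta_\theta$ of its type, counted in nominal order, and let $\sigma_j$ be that slot's nominal time. If the slot does not exist, set $\sigma_j=\infty$. Unused slots stay idle. When $\sigma_j$ is finite, we have $X_\theta(\sigma_j)\ge X'_\theta(\sigma_j)-\Delta_\theta\ge k$, so $\sigma_j\ge\tau_j$.

For an integer $t$, the condition $\tau_j\le t<\sigma_j$ means
$$X'_\theta(t)-\Delta_\theta<k\le\lceil X_\theta(t)\rceil.$$
At most $2\Delta_\theta+1$ values of $k$ satisfy it. Together with (5), this proves property 4 for medium classes.

Finally, set $\tau_j=r_j$ and $\sigma_j=\infty$ for every huge job. A huge class has at most $K_c$ jobs, so all four properties hold. ∎

## 6 Inserting the Remaining Jobs

Some jobs are missing from $\mathcal S_0$, and others have slots that come too late. We treat both kinds in the same way, beginning with an operation on two machines.

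**Lemma 8 (Clearing a Cell).** *A cell consists of two machines and a window $[a,a+3p)$. Suppose that $n'$ jobs start in the cell and that the two machines are busy for a total time $v<p$ in the window. Then we can make one machine idle throughout $[a+p,a+2p)$. The schedule changes only inside the cell, no job starts earlier, and the total delay is at most $n'v$.*

*Proof.* Any job of the first machine that meets $[a+p,a+2p)$ lies inside the window, since $v<p$. Move these jobs, of total size $v_1$, to the second machine. On that machine, run the jobs in order of their old start times, each as early as possible but not before its old start time.

Consider the second machine's backlog, meaning the unfinished work whose old start time has passed. It exceeds the original backlog by at most $v_1$. This excess does not grow after $a+2p$. While positive, it decreases at unit rate whenever the machine was originally idle.

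In $[a+2p,a+3p)$, the machine was originally idle for at least $p-(v-v_1)>v_1$ time. The excess therefore vanishes at an originally idle time inside the window, and the schedule is unchanged from then on. Only jobs starting in the cell are delayed. Each waits only for work originally done in the cell, so its delay is at most $v$. ∎

**Lemma 9 (Insertion).** *Let $\mathcal S$ be a schedule of some of the jobs, and let $\mathcal C$ be a set of jobs with sizes in $(p/4,p]$, where $1\le p\le4U$. Each $j\in\mathcal C$ has times $r_j\le\tau_j\le\sigma_j\le\infty$ with $\tau_j\le H$, and belongs to $\mathcal S$ whenever $\sigma_j<\infty$. Suppose that every time lies in at most $K$ of the intervals $[\tau_j,\sigma_j)$.*

*In polynomial time we can choose $\mathcal C'\subseteq\mathcal C$, containing every job with $\sigma_j=\infty$, and schedule its jobs afresh at times $s_j\ge\tau_j$. This delays the other jobs by a total of $D$, where*
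$$D+\sum_{j\in\mathcal C'}(s_j-\tau_j)+\sum_{j\in\mathcal C\setminus\mathcal C'}(\sigma_j-\tau_j)=O\!\left(U+\frac{KU}{m}+\Big(\frac{K^2p\,nU^2}{m^2}\Big)^{1/3}\right).$$

*Proof.* We may assume $K\le n$. Fix $\lfloor m/2\rfloor$ disjoint pairs of machines, and divide time into windows of length $3p$. An interval of length $\ell$ made of whole windows contains $Q=\lfloor m/2\rfloor\ell/(3p)\ge m\ell/(9p)$ cells.

**Epochs.** Starting at time $0$, we divide time into consecutive *epochs* made of whole windows. For epoch $e$, let $\ell_e$ be its length and $Q_e$ its number of cells. Let $n_e$ be the number of jobs that $\mathcal S$ starts in it, and $v_e$ the total busy time of $\mathcal S$ in it. Each epoch is the shortest nonempty one satisfying
$$Q_e\ge2K,\qquad Q_e\,p>4v_e,\qquad\ell_eQ_e^2\ge n_ev_e.\tag{6}$$
Such an epoch exists because $n_e\le n$ and $v_e\le U$. If it has more than one window, removing the last window violates one of these conditions. Consequently,
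$$\ell_e=O\!\left(p+\frac{Kp}{m}+\frac{v_e}{m}+\Big(\frac{n_ev_ep^2}{m^2}\Big)^{1/3}\right).\tag{7}$$
We need epochs only up to the one after that containing the last $\tau_j$, so the construction takes polynomial time.

By Markov's inequality, at least $Q_e/2\ge K$ cells of epoch $e$ have both at most $4n_e/Q_e$ job starts and at most $4v_e/Q_e<p$ busy time. Lemma 8 clears each such cell at cost at most $16n_ev_e/Q_e^2\le16\ell_e$. Different cells do not interfere.

**Insertion.** Let $M_e$ be the number of jobs of $\mathcal C$ with $\tau_j$ in epoch $e$. Put such a job in $\mathcal C'$ if $\sigma_j$ exceeds the right endpoint of the epoch. Its interval then contains that endpoint, so at most $\min\{K,M_e\}$ jobs are chosen from this epoch.

Remove all jobs of $\mathcal C'$ from the schedule, which makes no cell fuller. Place those chosen from epoch $e$ in distinct cleared cells of epoch $e+1$. Each has $s_j-\tau_j\le\ell_e+\ell_{e+1}$ and causes a delay of at most $16\ell_{e+1}$.

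For the unchosen jobs, $[\tau_j,\sigma_j)$ lies inside the epoch. These intervals have total length at most $\min\{K,M_e\}\ell_e$. The quantity to be bounded is therefore
$$O\Big(\sum_e\min\{K,M_e\}\,(\ell_e+\ell_{e+1})\Big).$$

**Summation.** We substitute (7) and use $\sum_eM_e\le4U/p$, $\sum_en_e\le n$ and $\sum_ev_e\le U$. Bounding the minimum by $M_e$, the first two terms contribute $O(U+KU/m)$. Bounding it by $K$, the third contributes $O(KU/m)$.

For the last term, use $\min\{K,M_e\}\le K^{2/3}M_e^{1/3}$. With either $e'=e$ or $e'=e+1$ throughout, Hölder's inequality gives
$$\Big(\frac{K^2p^2}{m^2}\Big)^{1/3}\sum_e(M_en_{e'}v_{e'})^{1/3}\le\Big(\frac{K^2p^2}{m^2}\cdot\frac{4U}{p}\cdot n\cdot U\Big)^{1/3}.$$
This proves the bound. ∎

**Theorem 1.** *There is a deterministic polynomial-time $O((n/m)^{3/7}\log^3n)$-approximation algorithm for non-preemptive total flow time on $m\ge2$ identical machines, where $m$ is part of the input and $n>m$.*

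*Proof.* For each guess and origin from Section 2.2, we solve the LP. If it is feasible, we construct $\mathcal S_0$ by Lemma 7 and apply Lemma 9 to the classes one at a time. This schedules every job. We return the best schedule found.

For class $c$, we have $p=4^{c+1}\lambda$ and $K=O(m\lambda^3\log^2n/2^c)$. Hence
$$\frac{KU}{m}=O(\lambda^3U\log^2n),\qquad\frac{K^2p}{m^2}=O(\lambda^7\log^4n).$$
Since $n\le\lambda^2U$, the bound in Lemma 9 is $O(\lambda^3U\log^2n)$. Over all classes, these bounds sum to $O(\lambda^3U\log^3n)$.

Apart from delays counted in the terms $D$, a job that is not small starts either at its time $s_j$ from Lemma 9 or by $\sigma_j+O(\lambda\log n)$. The remaining contributions to total flow time are therefore:

- the flow time of the small jobs in $\mathcal S_0$, which is $O(\lambda^3U\log n)$;
- $\sum_j(\tau_j-r_j)\le U+n$;
- the shifts in Lemma 7, which total $O(n\lambda\log n)=O(\lambda^3U\log n)$;
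- the processing times, which total at most $U$.

The schedule thus costs $O(\lambda^3U\log^3n)$. By Lemma 3, the LP is feasible for a guess with $U\le2\,\mathsf{OPT}$, and (1) gives the ratio. ∎

## 7 Lower Bound for Polynomial-Time Algorithms

We reduce from 3-Partition, which is strongly NP-hard [6]. An instance consists of integers $a_1,\dots,a_{3u}\in(B/4,B/2)$ with sum $uB$. The question is whether they can be partitioned into triples of sum $B$. Notation in this section is independent of the algorithm.

We repeat the instance in many phases, with slightly smaller jobs in each phase. For a no-instance, most phases leave a job behind, and later phases cannot make up the loss. A final series of bursts makes each leftover job expensive.

### 7.1 The Construction

For an integer $\lambda\ge2$, put
$$k=\lambda^2,\qquad S=2kB,\qquad\eta=\lambda^{-3}.$$
For $i=1,\dots,k$, put $S_i=S+(k-i)B$ and $G_i=3S_i+B\le4.5S$.

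Starting at time $0$, there are $k$ consecutive *phases*. Phase $i$ consists of $u$ *rounds*, each a *gap* of length $G_i$ followed by a *wall* of length $S/2$. Let $T\le5kuS$ be the end of the last phase. We release three kinds of jobs.

- **Items.** At the start of phase $i$, release $3u$ jobs of sizes $S_i+a_1,\dots,S_i+a_{3u}$.
- **Stream jobs.** At each multiple of $\eta$ in $[0,T)$, release $m-1$ jobs of size $\eta$ if the time is in a gap, and $m$ such jobs if it is in a wall. Gaps and walls are half-open intervals with integer endpoints.
- **Burst jobs.** For $h=0,\dots,\lambda^3$, a *burst* begins at $T+hS/2$. It consists of $\lambda^4$ batches, released $\eta'=S/\lambda^5$ apart, each containing $m$ jobs of size $\eta'$. A burst lasts $S/\lambda\le S/2$.

Counting the jobs gives
$$\lambda^7\le n\le3u\lambda^2+10muB\lambda^7+2m\lambda^7\le15muB\lambda^7.\tag{8}$$

### 7.2 Analysis

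**Lemma 10 (Yes-Instances).** *If the partition exists, then $\mathsf{OPT}\le22mu^2kS$.*

*Proof.* Run every stream job and burst job on release. This leaves one machine free throughout each gap, where we run one triple of the current phase.

The stream jobs cost at most $5mkuS$. The burst jobs cost $m(\lambda^3+1)S/\lambda\le2mkS$. Each of the $3uk$ items finishes within its own phase, and so costs at most $5uS$. ∎

**Lemma 11 (No-Instances).** *If the partition does not exist, then $\mathsf{OPT}\ge kS\lambda^3/16$.*

*Proof.* Suppose a schedule costs less than $kS\lambda^3/16$. Let $\alpha(t)$ be the number of stream jobs that are released but unfinished at time $t$.

**Step 1: Capacity available to items.** Let $\Lambda(t)$ be the stream work that would be done by time $t$ if every stream job ran on release. Its slope is $m-1$ in gaps and $m$ in walls. The stream work actually done by time $t$ lies between $\Lambda(t)-\eta\alpha(t)$ and $\Lambda(t)$. Hence, for $0\le t\le t'\le T$,
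$$\text{item work in }[t,t']\ \le\ \text{gap time in }[t,t']+\eta\alpha(t').\tag{9}$$

**Step 2: A separating time in each wall.** Number the rounds $g=1,\dots,ku$. Let $x_g$ be four times the average of $\eta\alpha(t)$ over wall $g$. Since $\int\alpha(t)\,dt$ is at most the cost of the schedule,
$$\sum_gx_g\le\frac{8\eta}{S}\int\alpha(t)\,dt<\frac k2.\tag{10}$$

The times with $\eta\alpha(t)>x_g$ occupy less than a quarter of wall $g$. So some $t'$ in its last quarter has $\eta\alpha(t')\le x_g$. By (9), the item work between the start of the wall and $t'$ is at most $x_g<k/2\le S/4$, which is half the wall's length.

It follows that the first three quarters of the wall contain a time $t_g$ at which no item is running and $\eta\alpha(t_g)\le x_g$. Put $t_0=0$.

**Step 3: Many items are left behind.** Let round $g$ belong to phase $i$, and let $I_g$ be the set of items run between $t_{g-1}$ and $t_g$. By (9), their total size is at most $G_i+x_g$. They come from phases $1,\dots,i$, so each has size greater than $S_i$. Since $4S_i-G_i=S_i-B\ge k>x_g$, we have $|I_g|\le3$.

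Call a phase *clean* if $x_g<1$ in all its rounds. By (10), more than $k/2$ phases are clean. In a clean phase $i$, each $I_g$ has total size at most $G_i=3S_i+B$, because item sizes are integers.

An item from an earlier phase has size greater than $S_i+B$. Thus, if $|I_g|=3$ in a clean phase, all three items belong to phase $i$, and their numbers $a_l$ sum to at most $B$. If this happened in all $u$ rounds, the triples would use all $3u$ numbers. Each would then have sum exactly $B$, giving a partition.

Hence each clean phase runs at most $3u-1$ items, and every phase runs at most $3u$. More than $k/2$ items therefore start after $t_{ku}\ge T-S/2$.

**Step 4: Each leftover item is expensive.** A leftover item that starts after $T+\lambda^3S/2$ has flow time at least $S\lambda^3/2$.

Any other leftover item starts at most $S/2$ before the beginning of some burst. Its size exceeds $S$, so it occupies a machine throughout that burst.

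Suppose $y$ items do so for the same burst. Between $l\eta'$ and $(l+1)\eta'$ time units into the burst, $m(l+1)$ of its jobs have been released, and at most $(m-y)l$ have finished. At least $y(l+1)$ are therefore unfinished. Summing over $l=0,\dots,\lambda^4-1$, the flow time of this burst's jobs is at least
$$y\,\eta'\lambda^8/2=y\,S\lambda^3/2.$$

Each leftover item thus accounts for a separate cost of $S\lambda^3/2$. The total is at least $kS\lambda^3/4$, a contradiction. ∎

**Theorem 2.** *For every fixed $m\ge2$ and $\varepsilon>0$, it is NP-hard to approximate non-preemptive total flow time on $m$ identical machines within a factor $n^{3/7-\varepsilon}$.*

*Proof.* Put $N=15muB$ and $\lambda=N^{\lceil1/\varepsilon\rceil}$. The construction has size polynomial in $u$ and $B$. By Lemmas 10 and 11 and inequality (8), the ratio between the bounds for no-instances and yes-instances is
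$$\frac{\lambda^3}{352mu^2}\ \ge\ \frac{n^{3/7}}{N^3}\ >\ n^{3/7-\varepsilon}.$$
The last inequality uses $n^\varepsilon\ge\lambda^{7\varepsilon}\ge N^7$. An $n^{3/7-\varepsilon}$-approximation would therefore decide 3-Partition in time polynomial in $u$ and $B$. ∎

## References

[1] A. Antoniadis, F. Hüffner, P. Lenzner, C. Moldenhauer, A. Souza. Balanced interval coloring. STACS 2011. arXiv:1012.3932.

[2] N. Bansal, H.-L. Chan, R. Khandekar, K. Pruhs, B. Schieber, C. Stein. Non-preemptive min-sum scheduling with resource augmentation. FOCS 2007.

[3] N. Bansal, J. Kulkarni. Minimizing flow-time on unrelated machines. STOC 2015. arXiv:1401.7284.

[4] N. Bansal, L. Rohwedder, O. Svensson. Flow time scheduling and prefix Beck-Fiala. STOC 2022. arXiv:2202.02217.

[5] A. Berger, V. Bonifaci, F. Grandoni, G. Schäfer. Budgeted matching and budgeted matroid intersection via the gasoline puzzle. *Mathematical Programming*, 2011.

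[6] M. R. Garey, D. S. Johnson. *Computers and Intractability*. Freeman, 1979.

[7] Y. Geng, E. Sun, Z. Yang, Y. Zhang. Online flow time minimization: Tight bounds for non-preemptive algorithms. arXiv:2511.03485, 2025.

[8] A. Gupta, A. Kumar, J. Li. Non-preemptive flow-time minimization via rejections. ICALP 2018.

[9] S. Im, S. Li, B. Moseley, E. Torng. A dynamic programming framework for non-preemptive scheduling problems on multiple machines. SODA 2015.

[10] H. Kellerer, T. Tautenhahn, G. J. Woeginger. Approximability and nonapproximability results for minimizing total flow time on a single machine. *SIAM Journal on Computing*, 1999.

[11] S. Leonardi, D. Raz. Approximating total flow time on parallel machines. *Journal of Computer and System Sciences* 73(6):875–891, 2007. Preliminary version in STOC 1997.

[12] L. Lovász, J. Spencer, K. Vesztergombi. Discrepancy of set-systems and matrices. *European Journal of Combinatorics*, 1986.

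[13] D. de Werra. Equitable colorations of graphs. *Revue française d'informatique et de recherche opérationnelle*, 1971.
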